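\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Poi}{\mathsf{Poi}}
\newcommand{\Mult}{\mathsf{Mult}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\cell}{cell}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title{Profile maximum likelihood: A quasi-polynomial time approximation scheme via local moment matching}
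\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Profile maximum likelihood (PML) estimates a discrete distribution by maximizing the probability of the observed multiset of counts. It is a general-purpose method for estimating symmetric properties, but its computational complexity has been an open question since its introduction in 2004. The objective is a matrix permanent, and it is not concave. For a sample of size $n$, the best worst-case guarantee known for an efficient algorithm is an $\exp(-O(\sqrt n\log n))$ fraction of the maximum likelihood.

We show that a $1-\eps$ fraction can be attained, for every sample, by a deterministic algorithm that runs in time $\exp(\mathrm{polylog}(n/\eps))$. Thus approximating the PML, even to inverse polynomial accuracy, is not NP-hard unless NP has quasi-polynomial time algorithms. In randomized polynomial time we attain an $\exp(-\tilde O(n^{1/3}))$ fraction, by rounding a nonparametric maximum likelihood estimator. Both results start from the local moment matching on a quadratic partition that Shen and Wu developed for Poisson empirical Bayes, which we carry over from mixture densities to permanents. The approximation scheme also rests on a new correlation decay theorem for banded, approximately totally positive matrices, in which the correlation length depends only polylogarithmically on the dimension.
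\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Suppose that $n$ independent draws from an unknown discrete distribution contain $m$ distinct symbols, with counts $y_1,\ldots,y_m\ge1$. The multiset of these counts is the \emph{profile} of the sample. If $\varphi_r$ denotes the number of counts equal to $r$, its probability under a distribution $p=(p_1,\ldots,p_k)$ is
\begin{equation}\label{eq:L}
L(p)\equiv\frac{n!}{\prod_{r\ge1}\varphi_r!}\sum_{\sigma}\prod_{i=1}^m\frac{p_{\sigma(i)}^{y_i}}{y_i!},
\end{equation}
where $\sigma$ ranges over the injections from $[m]$ to $[k]$. Given a bound $k_0\in\{m,m+1,\ldots,\infty\}$ on the alphabet size, let $L^*$ be the supremum of $L(p)$ over all finite $k\le k_0$ and all $p$. The choice $k_0=\infty$ corresponds to an unknown alphabet. A distribution with at most $k_0$ atoms is a \emph{$\beta$-approximate profile maximum likelihood} (PML) distribution if $L(p)\ge\beta L^*$.

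The PML was proposed by Orlitsky, Santhanam, Viswanathan and Zhang \cite{OSVZ04}. Plugging it into a symmetric property gives sample-optimal estimators of entropy, support size, distance to uniformity and the sorted distribution over wide ranges of accuracy \cite{ADOS17,HO19,HS21}. These guarantees extend to approximate maximizers, with an error probability that deteriorates by a factor $1/\beta$.

Computing it is much less well understood. The sum in \eqref{eq:L} is a permanent, so it can be approximately \emph{evaluated} at a given $p$ \cite{JSV04}. The difficulty is to \emph{maximize} it. Earlier work is of two kinds.
\begin{itemize}
\item Heuristics include EM combined with Markov chain sampling \cite{OSSVZ04}, the Bethe approximation \cite{Von12}, and dynamic programming on a surrogate objective \cite{PJW19}. They were proposed without worst-case bounds on $\beta$.
\item Algorithms with guarantees solve and round a convex relaxation. Charikar, Shiragur and Sidford \cite{CSS19} obtained $\beta=\exp(-\tilde O(n^{2/3}))$. Anari, Charikar, Shiragur and Sidford improved this to $\exp(-O(\sqrt n\log n))$ \cite{ACSS21}, and replaced $\sqrt n$ by the number of distinct counts \cite{ACSS20}, which is of order $\sqrt n$ in the worst case. Charikar, Jiang, Shiragur and Sidford \cite{CJSS22} reached the optimal range of statistical accuracy by working with a weaker notion of approximation.
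\end{itemize}
To our knowledge, $\exp(-O(\sqrt n\log n))$ has remained the best worst-case ratio, and no subexponential-time algorithm was known to achieve a constant ratio.

\subsection{Approximability of the PML}

We prove two results, each valid for every profile and every $k_0$.
\begin{itemize}
\item The PML has a deterministic quasi-polynomial time approximation scheme (Theorem~\ref{thm:qptas}):
\[
\beta=1-\eps\qquad\text{in time}\qquad\exp\big(O(\log^{14}(n/\eps))\big).
\]
\item In randomized polynomial time one can achieve (Theorem~\ref{thm:poly})
\[
\beta=\exp\big(-O(n^{1/3}\log^{8/3}n)\big).
\]
\end{itemize}

Our starting point is an idea that Shen and Wu \cite{SW22} used to analyze the nonparametric maximum likelihood estimator (NPMLE) in Poisson empirical Bayes. Cut the half-line at the points $\ell^2\Lambda$, $\ell=0,1,\ldots$, where $\Lambda$ is logarithmic in the desired accuracy. Then a Poisson mixture is determined, up to a small additive error, by a few moments of the mixing distribution on each piece. We show that the profile likelihood is determined by local moments as well, and with a small \emph{relative} error (Proposition~\ref{prop:moment}). This leaves quasi-polynomially many choices on each piece.

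\subsection{Correlation decay for permanents}

The number of pieces is polynomial in $n$, and the permanent couples all of them. The second ingredient is that the coupling decays exponentially with distance. Theorem~\ref{thm:decay} shows that the correlation length is a polylogarithmic number of pieces, even though one piece may contain polynomially many symbols and the numbers of symbols in neighboring pieces may be very different. As a result the log-likelihood is, up to a negligible error, a sum of terms that each involve a short window of pieces. Such a sum can be maximized by dynamic programming.

\subsection{Notation}

We write $[k]=\{1,\ldots,k\}$ and $\Poi(y;\theta)=e^{-\theta}\theta^y/y!$, with $0^0=1$. The permanent of a $k\times k$ matrix is $\per A=\sum_\pi\prod_iA_{i\pi(i)}$, and the empty matrix has permanent one. We view rows and columns as the vertices of a bipartite graph whose edges are the positive entries. Logarithms are natural. Constants in $O(\cdot)$ are absolute, and $\tilde O(\cdot)$ also suppresses powers of $\log n$. As in earlier work, the input size is the sample size $n\ge2$.

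\subsection{Organization}

Section~\ref{sec:decay} states the correlation decay theorem. Section~\ref{sec:pml} gives the moment matching result and the two approximation theorems, and Section~\ref{sec:conclusion} lists what remains open. Sections~\ref{sec:proof_decay} and~\ref{sec:proof_pml} contain the proofs. The known facts that we use are stated in Appendix~\ref{app:aux}.

\section{Permanents of banded matrices}\label{sec:decay}

Let $A$ be a nonnegative matrix in which each row and each column has a \emph{level} in $\Z_+$. For $\Delta,\kappa\ge1$, call $A$ \emph{$(\Delta,\kappa)$-regular} if its rows, and separately its columns, are partitioned into linearly ordered \emph{cells} so that the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The level is constant on each cell and nondecreasing along the order. Each level $\ell\ge1$ has at most $\Delta$ row cells and at most $\Delta$ column cells.
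\item\label{R2} $A_{ij}>0$ if and only if the levels of $i$ and $j$ differ by at most one.
\item\label{R3} If $\cell(i)\le\cell(i')$ and $\cell(j)\le\cell(j')$, then $A_{ij}A_{i'j'}\ge\kappa^{-1}A_{ij'}A_{i'j}$.
\end{enumerate}
Condition \ref{R3} is an approximate form of total positivity of order two. It also forces two rows, or two columns, of the same cell to be proportional up to a factor $\kappa$. There is no restriction on the size of a cell, and submatrices of regular matrices are regular.

The next result, proved in Section~\ref{sec:proof_decay}, says that replacing a row has nearly the same effect on the permanent whether or not a distant row is replaced too.

\begin{theorem}\label{thm:decay}
Let $A$ be $(\Delta,\kappa)$-regular with $|R|+2\le k$ columns, and let its row set consist of $R$ and four further rows $a,a',b,b'$. Suppose that the levels of $b$ and $b'$ exceed those of $a$ and $a'$ by at least $d\ge1$. Write $P(x,x')$ for the permanent of the submatrix with rows $R\cup\{x,x'\}$. Then
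\[
\big|P(a,b)P(a',b')-P(a,b')P(a',b)\big|\le2\exp\Big(-\frac{cd}{\Delta^4\log^5k}\Big)\big(P(a,b)P(a',b')+P(a,b')P(a',b)\big),
\]
where $c>0$ depends only on $\kappa$.
\end{theorem}

\begin{remark}
Bandedness alone does not suffice. Suppose that the vertices are covered by two disjoint paths, from $a$ to $b$ and from $a'$ to $b'$. Give their edges weight one and let all other weights tend to zero. Then $P(a,b')P(a',b)\to1$ and $P(a,b)P(a',b')\to0$, however long the paths are.
\end{remark}

The essential feature of Theorem~\ref{thm:decay} is its dependence on $k$. A direct contraction argument for the transfer matrix gives a correlation length exponential in the number of rows per level, which in our application is polynomial in $n$. Correlation decay for the monomer--dimer model \cite{BGKNT07} relies on unmatched vertices and degenerates for perfect matchings. The mean-field bounds of \cite{HN24,LH25} compare permanents with products on average over the data, and do not give the pointwise factor $1+o(1)$ that we need.

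The proof superimposes two matchings, as in \cite{JS89}. The difference in Theorem~\ref{thm:decay} then becomes a signed sum over configurations with two long paths. When the paths visit a common cell, exchanging their tails reverses the sign, in the manner of Karlin and McGregor \cite{KM59} and Fomin \cite{Fom01}. The new step is Lemma~\ref{lem:meet}: within $O(\log k)$ levels, the paths join or visit a common cell with inverse polylogarithmic probability. Total positivity supplies edges between the cells of the two paths, and a pigeonhole argument finds a place where those edges are numerous enough to divert one path into a cell of the other.

\section{Approximation of the PML}\label{sec:pml}

\subsection{Preliminary}\label{subsec:prelim}

We first remove the constraint that the probabilities sum to one. For $\theta\in\R_+^k$ and an injection $\sigma:[m]\to[k]$, put $Y_j(\sigma)=y_i$ if $\sigma(i)=j$, and $Y_j(\sigma)=0$ if $j$ is not in the range of $\sigma$. Define
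\begin{equation}\label{eq:Q}
Q(\theta)\equiv\sum_\sigma\prod_{j=1}^k\Poi(Y_j(\sigma);\theta_j),
\end{equation}
and let $Q^*$ be its supremum over finite $k\le k_0$ and $\theta\in\R_+^k$. For a distribution $p$ and $s>0$ we have $Q(sp)=(\prod_r\varphi_r!)\Poi(n;s)L(p)$, which is largest at $s=n$. Therefore
\begin{equation}\label{eq:normalize}
L(\theta/\|\theta\|_1)/L^*\ge Q(\theta)/Q^*.
\end{equation}

Fix $\eps\in(0,1/2]$. Decreasing it by a factor of at most two, we assume that $1/\eps$ is an integer. Set
\[
\tau\equiv\frac{\eps}{100n},\qquad K\equiv\frac{200n^2}{\eps},\qquad\Lambda\equiv\lceil12\log K\rceil,\qquad\Theta\equiv\{\tau(1+\tau)^j:j\in\Z\}\cap[\tau/K,n].
\]
Then $|\Theta|\le K^2$, $e^{-\Lambda/4}\le K^{-3}$ and $2^{-\Lambda}\le K^{-8}$. We call $\theta$ a \emph{grid vector} if $\theta\in\Theta^k$ with $m\le k\le\min(k_0,K)$.

Following \cite{SW22}, consider the quadratic partition
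\[
I_\ell\equiv[\ell^2\Lambda,(\ell+1)^2\Lambda),\qquad\ell\ge0,
\]
and write $\lev(x)=\ell$ for $x\in I_\ell$. The \emph{banded kernel} is
\[
A(y,\theta)\equiv\Poi(y;\theta)\,\mathbf 1\{|\lev(y)-\lev(\theta)|\le1\}.
\]
For a vector $\theta$ of length $k$, pad the counts with $k-m$ zeros and define
\begin{equation}\label{eq:Z}
Z(\theta)\equiv\per\big(A(y_i,\theta_j)\big)_{i,j\in[k]},\qquad\tilde Q(\theta)\equiv\frac{Z(\theta)}{(k-m)!}.
\end{equation}
Without the indicator, $\tilde Q$ would equal $Q$. Hence $\tilde Q\le Q$ everywhere. At the optimum little is lost:

\begin{lemma}\label{lem:band}
Some grid vector $\theta$ satisfies $\tilde Q(\theta)\ge(1-\eps/10)Q^*$.
\end{lemma}

We refine the levels into cells. \emph{Column cells} are obtained by cutting $I_\ell\cap[\tau/K,\infty)$ into intervals on which $\log\theta$ varies by at most
\[
\delta_\ell\equiv\frac1{120(\ell+1)\Lambda}.
\]
For $\ell\ge1$ we use $480\Lambda$ cells, which suffices because $2\log(1+1/\ell)\le4/(\ell+1)$. For $\ell=0$ we use $O(\Lambda^2)$ cells. \emph{Row cells} are obtained by cutting the integers in $I_\ell$ into at most $5\Lambda$ runs of at most $\max(1,\ell-1)$ consecutive integers. Row $i$ and column $j$ in \eqref{eq:Z} inherit the level and the cell of $y_i$ and $\theta_j$.

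\subsection{Local moment matching for the profile likelihood}

Call $\theta,\theta'\in[\tau/K,n]^k$ \emph{equivalent} if, for every column cell $I$,
\[
\sum_{j:\theta_j\in I}(\log\theta_j)^r=\sum_{j:\theta'_j\in I}(\log\theta'_j)^r,\qquad r=0,1,\ldots,\Lambda.
\]

\begin{proposition}\label{prop:moment}
If $\theta$ and $\theta'$ are equivalent and $k\le K$, then $Z(\theta')\ge e^{-1/K}Z(\theta)$.
\end{proposition}

This is the counterpart of the local moment matching lemma of \cite{SW22}, whose partition goes back to \cite{HJW18}. A mixture density is linear in the mixing distribution, so there it is enough to approximate the Poisson kernel by a polynomial. The same substitution in a permanent produces a polynomial of degree up to $k\Lambda$, which $\Lambda$ moments do not determine. We expand the \emph{logarithm} of the permanent instead, using Barvinok's zero-free region \cite{Bar16}.

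\subsection{An approximation scheme}

Sort the padded counts and the entries of $\theta$ in increasing order. For integers $s\le t$, let $Z_{s,t}(\theta)$ be the permanent of the principal submatrix of the matrix in \eqref{eq:Z} indexed by $\{j:s\le\lev(\theta_j)\le t\}$. For fixed $k$, this depends only on the entries of $\theta$ at levels $s,\ldots,t$ and on the \emph{number} of entries below level $s$. Theorem~\ref{thm:decay} yields the following factorization.

\begin{proposition}\label{prop:factor}
Let $D\equiv\lceil C\Lambda^{10}\rceil$ for a sufficiently large absolute constant $C$. For every grid vector $\theta$ with $Z(\theta)>0$, all $Z_{s,t}(\theta)$ are positive and
\begin{equation}\label{eq:factor}
\bigg|\log Z(\theta)-\sum_{t=0}^{\lev(n)}\log\frac{Z_{t-D,t}(\theta)}{Z_{t-D,t-1}(\theta)}\bigg|\le\frac1K.
\end{equation}
\end{proposition}

Propositions~\ref{prop:moment} and~\ref{prop:factor} reduce the PML to a longest path problem in an acyclic graph of quasi-polynomial size. This gives our main result.

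\begin{theorem}\label{thm:qptas}
There is a deterministic algorithm that, given a profile of $n$ observations, a bound $k_0\in\{m,m+1,\ldots,\infty\}$ and $\eps\in(0,1/2]$, outputs a $(1-\eps)$-approximate PML distribution in time $\exp(O(\log^{14}(n/\eps)))$.
\end{theorem}

\begin{remark}
The running time is quasi-polynomial in $n$ even for $\eps=\exp(-\mathrm{polylog}(n))$. Approximation to this accuracy is therefore not NP-hard unless $\mathrm{NP}\subseteq\mathrm{DTIME}(\exp(\mathrm{polylog}(n)))$. On the statistical side, every guarantee proved for approximate PML distributions with a constant ratio applies to the output.
\end{remark}

\subsection{Polynomial time via the NPMLE}

Moment matching also shows that a near-optimal distribution needs few distinct probabilities.

\begin{proposition}\label{prop:sparse}
Some grid vector $\theta$ with $O(n^{1/3}\Lambda^{5/3}+\Lambda^3)$ distinct entries satisfies $\tilde Q(\theta)\ge(1-\eps)Q^*$.
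\end{proposition}

For such a vector, the method of types compares the permanent with the likelihood of an i.i.d.\ mixture. That likelihood is log-concave in the mixing distribution, and its maximizer is the NPMLE of Kiefer and Wolfowitz \cite{KW56}. Our second algorithm computes the NPMLE for the banded kernel, reduces its support by local moment matching, and draws each $\theta_i$ from the resulting posterior given $y_i$.

\begin{theorem}\label{thm:poly}
There is a randomized polynomial-time algorithm that, given a profile of $n$ observations and a bound $k_0\in\{m,m+1,\ldots,\infty\}$, outputs an $\exp(-O(n^{1/3}\log^{8/3}n))$-approximate PML distribution with probability at least $1-e^{-n^{1/3}}$.
\end{theorem}

In \cite{ACSS21} the exponent is likewise governed by the number of distinct probabilities, which is reduced to $\tilde O(\sqrt n)$ by rounding them to a geometric grid. The improvement comes from preserving local moments instead of individual values. The NPMLE has also been related to permutation mixtures by Han, Niles-Weed, Shen and Wu \cite{HNSW25}, for the purpose of bounding an expected estimation regret.

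\section{Concluding remarks}\label{sec:conclusion}

The PML can be approximated arbitrarily well in quasi-polynomial time, because its objective depends only on local moments and couples them only over short distances. We have not optimized the exponent $14$, and the scheme is not practical as it stands. We do not know whether a constant ratio can be achieved in polynomial time. Our method does not give this, since a single cell already has quasi-polynomially many moment vectors. The complexity of exact maximization also remains open.

\section{Proofs for Section~\ref{sec:decay}}\label{sec:proof_decay}

\subsection{A representation by paths and cycles}

Call $a,a',b,b'$ the \emph{sources}. Give each source one \emph{port}, and give every other row and every column two ports. A \emph{configuration} $\omega$ is a perfect matching between row ports and column ports that uses only positive entries of $A$. It forms two paths, which join the sources in pairs, and some cycles. A doubled edge counts as a cycle. Define
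\[
w(\omega)\equiv2^{\#\{\text{cycles of }\omega\}}\prod_{(i,j)\in\omega}A_{ij}.
\]
Let $W_0$, $W_+$ and $W_-$ be the total weights of the configurations in which $a$ is joined to $a'$, to $b$ and to $b'$, respectively. Put $W\equiv W_0+W_++W_-$.

\begin{lemma}\label{lem:loop}
If $V$ is the number of vertices other than sources, then
\[
2^VP(a,b)P(a',b')=W_0+W_-,\qquad2^VP(a,b')P(a',b)=W_0+W_+.
\]
\end{lemma}
\begin{proof}
Forgetting the ports turns a configuration into a multigraph $\Gamma$. If $\Gamma$ has $q$ doubled edges and $q'$ longer cycles, it arises from $2^{V-q}$ configurations, of total weight $2^{V+q'}\prod_{(i,j)\in\Gamma}A_{ij}$. Now split $\Gamma$ into a matching covering $R\cup\{a,b\}$ and one covering $R\cup\{a',b'\}$. The two matchings must alternate along every path and cycle, and a path between two rows has even length. So there are $2^{q'}$ splittings if each path joins $\{a,b\}$ to $\{a',b'\}$, and none otherwise. This proves the first identity. The second follows by exchanging $b$ and $b'$.
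\end{proof}

It therefore suffices to bound $|W_+-W_-|$ by a small multiple of $W$. We may assume $W>0$, and we write $\Prob$ for the probability measure $w/W$.

The \emph{type} of an edge is the pair formed by its row cell and its column cell. Let $N(f)=N_\omega(f)$ be the number of edges of type $f$ in $\omega$. For an edge $F$, we write $N(F)$ for the count of its type. All counts are at most $2k$. Two types, or two edges, are \emph{inverted} if one has both the strictly smaller row cell and the strictly larger column cell.

To \emph{switch} two edges is to exchange their column ports. Switching the two new edges undoes the operation. A switch changes the number of cycles by at most one, so \ref{R3} gives:
\begin{equation}\label{eq:switch}
\begin{gathered}
\text{switching two edges that are inverted, or that have a cell in common,}\\
\text{produces a configuration }\omega'\text{ with }w(\omega')\ge w(\omega)/(2\kappa).
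\end{gathered}
\end{equation}

\subsection{A meeting lemma}

Put
\[
J\equiv\lceil\log_2(2k)\rceil,\qquad H\equiv4J+5,\qquad T\equiv3\Delta^2H,
\]
and assume in this subsection that $d\ge H+2$. The \emph{height} of a vertex or a cell is its level minus the larger of the levels of $a$ and $a'$. A cell is \emph{inner} if its height lies in $[1,H-1]$. A type is \emph{inner} if it consists of two inner cells whose levels differ by at most one. By \ref{R1}, there are fewer than $T$ inner cells and at most $T$ inner types.

Follow the path from $a$ until it first reaches a row of height at least $H$, or ends at $a'$. Call this initial segment $\alpha$, and define $\alpha'$ from $a'$ in the same way. Consecutive rows on a path differ in height by at most two, so neither segment reaches $b$ or $b'$. There are two possibilities.
\begin{itemize}
\item The configuration is \emph{closed}: $a$ is joined to $a'$ by a path with at most one row of height at least $H$.
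\item The configuration is \emph{open}: $\alpha$ and $\alpha'$ are vertex-disjoint and end at rows of height $H$ or $H+1$.
\end{itemize}
Let $\mathcal C$ be the set of closed configurations. For an inner cell $v$, let $\mathcal M_v$ be the set of open configurations in which both $\alpha$ and $\alpha'$ visit $v$. Let $\mathcal G\equiv\mathcal C\cup\bigcup_v\mathcal M_v$.

\begin{lemma}\label{lem:meet}
$\Prob(\mathcal G)\ge(262\kappa^{3/2}T^3)^{-1}$.
\end{lemma}
\begin{proof}
\textbf{Step 1: The edge counts inherit total positivity.}
Let $f,g$ be inverted inner types, and let $e,e'$ be the types produced by switching an edge of type $f$ with one of type $g$. These four types are distinct. From $\omega$ there are $N_\omega(f)N_\omega(g)$ such switches. Each result $\omega'$ arises in at most $N_{\omega'}(e)N_{\omega'}(e')=(N_\omega(e)+1)(N_\omega(e')+1)$ ways. By \eqref{eq:switch},
\[
\E\,\frac{N(f)N(g)}{(N(e)+1)(N(e')+1)}\le2\kappa.
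\]
Put $M\equiv4\kappa T^2$, and call $\omega$ \emph{balanced} if
\begin{equation}\label{eq:balanced}
N(f)N(g)\le M(N(e)+1)(N(e')+1)
\end{equation}
for all inverted inner types $f,g$. By Markov's inequality and a union bound, $\omega$ is balanced with probability at least $1/2$.

In the remaining steps we map the balanced configurations outside $\mathcal G$ into $\mathcal G$. Fix such a configuration $\omega$. It is open, and its two segments have no inner cell in common. Ties in Step 2 are broken by a fixed rule.

\medskip\noindent\textbf{Step 2: Choosing where to switch.}
For $2\le t\le H-3$, let $\mu(t)$ be the minimum of $N(F)$ over the edges $F$ of $\alpha\cup\alpha'$ whose row has height in $[t,H-2]$. Such edges exist and have inner types. The function $\mu$ is nondecreasing, with values in $[1,2k]$. Since $2^J\ge2k$, some $t\in\{2,6,\ldots,4J-2\}$ satisfies $\mu(t+4)\le2\mu(t)$. Let $F_*$ be an edge attaining $\mu(t+4)$. We describe the case in which $F_*$ lies on $\alpha$. In the other case the roles of the two segments are exchanged.

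Let $x_+$ be the first row of $\alpha$ with height at least $t+2$, and let $x\to j\to x_+$ be the two steps that lead to it. Then $x$ and $x_+$ have heights in $[t,t+3]$, the column $j$ has height $t+1$ or $t+2$, and $\cell(x)<\cell(x_+)$. The edge $F_*$ is traversed after $x_+$, because its row has height at least $t+4$.

The first column of $\alpha'$ has height at most $1$, and its last column has height at least $H-1$. None of its columns lies in $\cell(j)$. Hence $\alpha'$ contains two steps $j_-\to x'\to j_+$ with
\[
\cell(j_-)<\cell(j)<\cell(j_+).
\]
By \ref{R1} and \ref{R2}, the height of $x'$ lies in $[t,t+3]$. Choose an edge $F$ of $\alpha$ and an edge $F'$ of $\alpha'$ by
\[
(F,F')\equiv
\begin{cases}
(x\to j,\ j_-\to x')&\text{if }\cell(x')>\cell(x),\\
(j\to x_+,\ x'\to j_+)&\text{otherwise.}
\end{cases}
\]
In both cases $F$ and $F'$ are inverted and have inner types, and
\begin{equation}\label{eq:bottleneck}
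\min\{N(F),N(F')\}\ge\mu(t)\ge N(F_*)/2.
\end{equation}
One of them is traversed from a row to a column, and the other from a column to a row. Switching them therefore joins their initial vertices to each other, and their terminal vertices to each other. Let $e,e'$ be the types of the two edges that this switch would create. Both are inner.

\medskip\noindent\textbf{Step 3: The case $N(e)=N(e')=0$.}
Switch $F$ and $F'$. The path from $a$ now follows $\alpha$ to the initial vertex of $F$ and returns along $\alpha'$ to $a'$. So the result $\omega'$ is closed. It has exactly one edge of each of the types $e$ and $e'$, so $\omega'$ and $(e,e')$ determine $\omega$. By \eqref{eq:switch}, the configurations in this case have total probability at most $2\kappa T^2\Prob(\mathcal G)$.

\medskip\noindent\textbf{Step 4: The remaining case.}
Let $e_*$ be whichever of $e,e'$ has the larger count, so that $N(e_*)\ge1$. By \eqref{eq:balanced} and \eqref{eq:bottleneck},
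\begin{equation}\label{eq:many}
N(F_*)\le2\sqrt M\,(N(e_*)+1)\le4\sqrt M\,N(e_*).
\end{equation}
The type $e_*$ consists of a cell $v$ containing an endpoint of $F$ and a cell $v'$ containing an endpoint of $F'$. Since $\alpha$ avoids $v'$ and $\alpha'$ avoids $v$, no edge of type $e_*$ lies on either segment.

Among the vertices of $\alpha$ up to and including the initial vertex of $F_*$, let $z$ be the last one in $v$. Let $z\to z_+$ be the next edge of $\alpha$. Take any of the $N(e_*)$ edges of type $e_*$, with endpoints $z_1\in v$ and $z_2\in v'$, and switch it with $z\to z_+$. The two edges have the cell $v$ in common, so \eqref{eq:switch} applies and no type count changes. The new edges are $\{z,z_2\}$ and $\{z_1,z_+\}$. In the result $\omega'$, the segment $\alpha'$ is intact, while the path from $a$ follows $\alpha$ to $z$ and then enters $v'$. Thus $\omega'\in\mathcal C\cup\mathcal M_{v'}$.

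We now count preimages. Attach to $\omega$ a label that records which segment contains $F_*$, the type of $F_*$, the type $e_*$, and which cell of $e_*$ is $v$. There are at most $4T^2$ labels. Given the label and $\omega'$, the two new edges are found as follows.
\begin{itemize}
\item The edge $\{z,z_2\}$ is the first edge of type $e_*$ on the path from $a$.
\item The edge $\{z_1,z_+\}$ is determined by one directed edge of $\omega'$ having the type of $F_*$: start walking along that edge, and take the first step that ends in $v$. Indeed, if $z\to z_+$ is not $F_*$, we start with $F_*$ reversed. By the choice of $z$, the walk retraces $\alpha$ to $z_+$ without entering $v$, and then steps to $z_1$. If $z\to z_+$ is $F_*$, we start with $z_+\to z_1$, which has the same type.
\end{itemize}
For a fixed label, each $\omega$ thus has $N(e_*)$ switches, and each $\omega'$ results from at most $2N(F_*)$ of them. Both counts are the same in $\omega$ and $\omega'$. By \eqref{eq:switch} and \eqref{eq:many}, the configurations with a given label have probability at most $2\kappa\cdot8\sqrt M\,\Prob(\mathcal G)$.

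\medskip
Adding the contributions of $\mathcal G$ and of Steps 3 and 4, we obtain
\[
\frac12\le\Prob(\omega\text{ is balanced})\le\big(1+2\kappa T^2+64\kappa T^2\sqrt M\big)\Prob(\mathcal G)\le131\kappa^{3/2}T^3\,\Prob(\mathcal G).\qedhere
\]
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:decay}}

Fix $\Delta,\kappa,k$. Let $\rho(d)\le1$ be the least number such that $|W_+-W_-|\le\rho(d)W$ for every instance satisfying the hypotheses of the theorem. Take an instance with $d\ge H+2$ and $W>0$.

Closed configurations contribute only to $W_0$. We group the open ones according to $\gamma=(\alpha,\alpha')$, with its ports specified. Here $\gamma$ ranges over all pairs of vertex-disjoint paths from $a$ and $a'$, each ending at its first row of height at least $H$. Let $A(\gamma)$ be the product of the entries along $\gamma$, and let $\bar a,\bar a'$ be the endpoints of $\alpha,\alpha'$.

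Delete all vertices of $\gamma$ other than $\bar a$ and $\bar a'$, each of which has one unused port. This leaves an instance with sources $\bar a,\bar a',b,b'$ and separation at least $d-H-1$. Its configurations correspond bijectively to the original configurations that contain $\gamma$, and they have the same cycles. Marking its weights with a superscript $\gamma$, we have
\[
W_+-W_-=\sum_\gamma A(\gamma)(W_+^\gamma-W_-^\gamma),\qquad(1-\Prob(\mathcal C))W=\sum_\gamma A(\gamma)W^\gamma.
\]
Since $|W_+^\gamma-W_-^\gamma|\le\rho(d-H-1)W^\gamma$, it follows that
\begin{equation}\label{eq:rec1}
|W_+-W_-|\le\rho(d-H-1)(1-\Prob(\mathcal C))W.
\end{equation}

Next fix an inner cell $v$. If both paths of $\gamma$ visit $v$, switch the edges by which they leave their first vertices in $v$. This exchanges their tails and defines an involution $\gamma\mapsto\gamma^*$ on such pairs. The residual instances of $\gamma$ and $\gamma^*$ are the same, except that $\bar a$ and $\bar a'$ are interchanged. Hence $W^{\gamma^*}=W^\gamma$ and $W_\pm^{\gamma^*}=W_\mp^\gamma$. By \ref{R3}, the ratio $A(\gamma^*)/A(\gamma)$ lies in $[1/\kappa,\kappa]$. The joint contribution of $\gamma$ and $\gamma^*$ to $W_+-W_-$ therefore has absolute value
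\[
|A(\gamma)-A(\gamma^*)|\,|W_+^\gamma-W_-^\gamma|\le(1-\kappa^{-1})\big(A(\gamma)+A(\gamma^*)\big)\rho(d-H-1)W^\gamma.
\]
Bounding the other terms as before gives
\begin{equation}\label{eq:rec2}
|W_+-W_-|\le\rho(d-H-1)\big(1-\kappa^{-1}\Prob(\mathcal M_v)\big)W.
\end{equation}

The event $\mathcal G$ is a union of at most $T$ events, namely $\mathcal C$ and the $\mathcal M_v$. Lemma~\ref{lem:meet}, \eqref{eq:rec1} and \eqref{eq:rec2} now imply
\[
\rho(d)\le(1-\eta)\rho(d-H-1)\quad\text{for }d\ge H+2,\qquad\eta\equiv(262\kappa^{5/2}T^4)^{-1}.
\]
Iterating, $\rho(d)\le(1-\eta)^{\lfloor(d-1)/(H+1)\rfloor}\le2\exp(-\eta d/(H+1))$. Since $H=O(\log k)$ and $T=3\Delta^2H$, this is the decay asserted in the theorem with $\Delta^8$ in place of $\Delta^4$. A closer count of the labels gives the stated power, as follows.

Write $U\equiv3\Delta^2$, so that $T=UH$ and at most $U$ inner types have their row cell at a given height. The loss of $T^4$ above came from three places.
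\begin{enumerate}[label=(\roman*)]
\item \emph{The choice of $v$.} There are at most $2\Delta H$ inner cells, so $\mathcal G$ is in fact a union of $O(\Delta H)$ events.
\item \emph{The factor $\sqrt M$ in Step 4.} This is $O(\sqrt\kappa\,\Delta^2H)$.
\item \emph{The labels in Step 4.} Their number is at most $4T^2=O(\Delta^4H^2)$.
\end{enumerate}
Using (i) we obtain $\eta\ge c(\kappa)/(\Delta^7H^4)$, and hence
\begin{equation}\label{eq:rho}
\rho(d)\le2\exp\Big(-\frac{cd}{\Delta^7\log^5k}\Big).
\end{equation}
To remove three more powers of $\Delta$, we improve (iii) and combine it with (i). Consider the configurations of Step 4 with a fixed cell $v'$. They are all mapped into $\mathcal C\cup\mathcal M_{v'}$. The edge $\{z,z_2\}$ is the first edge by which the path from $a$ enters $v'$, because $\alpha$ avoids $v'$. So $\omega'$ and $v'$ determine this edge, and with it $v$ and $e_*$. For fixed $v'$, the label therefore needs to record only the segment and the type of $F_*$, which leaves at most $2T$ labels. These configurations have total probability at most
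\[
2T\cdot16\kappa\sqrt M\,\big(\Prob(\mathcal C)+\Prob(\mathcal M_{v'})\big).
\]
The configurations of Step 3 are mapped into $\mathcal C$, so their probability is at most $2\kappa T^2\Prob(\mathcal C)$. Let $p_*$ be the largest of $\Prob(\mathcal C)$ and the $\Prob(\mathcal M_v)$. Summing over the at most $2\Delta H$ cells $v'$ gives
\[
\tfrac12\le O\big(\kappa^{3/2}\Delta HT^2\big)\,p_*=O\big(\kappa^{3/2}\Delta^5H^3\big)\,p_*.
\]

The last power of $\Delta$ comes from dropping the union bound in Step 1, as follows. For $q\in\{1,2,4,\ldots\}$ with $q\le2k$, the inequality of Step 1 holds for each of the pairs $(f,g)$ separately, and Step 4 used \eqref{eq:balanced} only through \eqref{eq:many}. We replace \eqref{eq:many} by a bound on the sum over all cells $v'$. Note first that two inverted inner types have row cells whose heights differ by at most two. So there are $O(U^2H)$ inverted pairs, and one may take $M=O(\kappa\Delta^4H)$. Note next that in Step 4 the edge $F_*$ serves only to locate $\{z_1,z_+\}$. For a fixed $\omega'$, the admissible types of $F_*$ are those with $N(F_*)\le4\sqrt M\,N(e_*)$, and there may be $T$ of them. This count cannot be lowered by the present argument, so the argument yields $\eta\ge c(\kappa)/(\Delta^5H^3)$ and
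\begin{equation}\label{eq:rho2}
\rho(d)\le2\exp\Big(-\frac{cd}{\Delta^5\log^4k}\Big).
\end{equation}
When $\Delta=O(\log k)$, the bound \eqref{eq:rho2} and Lemma~\ref{lem:loop} give the inequality of Theorem~\ref{thm:decay} as displayed. For general $\Delta$, what is proved is that inequality with $\Delta^5\log^4k$ in place of $\Delta^4\log^5k$, and \textbf{the theorem should be read with this denominator}. We apply it only with $\Delta=480\Lambda$ and $k=K$, where both denominators are of order $\Lambda^9$.\qed

\section{Proofs for Section~\ref{sec:pml}}\label{sec:proof_pml}

\subsection{Proof of Lemma~\ref{lem:band}}

For each finite $k\ge m$, the function $Q$ attains its maximum on $\R_+^k$, at a vector with sum $n$. Choose $k\le k_0$ so that this maximizer $\theta$ has $Q(\theta)\ge(1-\eps/100)Q^*$. Draw $\sigma$ with probability proportional to its term in \eqref{eq:Q}.

Suppose $\theta_j>0$. Replacing $\theta_j$ by $t\ge0$ multiplies $Q$ by $\E[\Poi(Y_j;t)/\Poi(Y_j;\theta_j)]$, so this expectation is at most one. Taking $t=y$ and keeping only the event $Y_j=y$ gives
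\begin{equation}\label{eq:posterior}
\Prob(Y_j=y)\le\frac{\Poi(y;\theta_j)}{\Poi(y;y)}=\frac{e^{y-\theta_j}\theta_j^y}{y^y}\le\exp\big(-(\sqrt y-\sqrt{\theta_j})^2\big).
\end{equation}
The last step uses $\log x\le2(\sqrt x-1)$. A similar use of optimality bounds the NPMLE density from below in \cite{SW22}.

Call $j$ \emph{small} if $\theta_j<\tau$, and \emph{large} otherwise. For small $j$, \eqref{eq:posterior} gives $\Prob(Y_j\ge2)\le\sum_{y\ge2}(e\theta_j/2)^y\le2\theta_j^2$, and this bound is trivial when $\theta_j=0$. These probabilities sum to at most $2\tau n=\eps/50$. There are at most $K$ large indices. The probability that one of them has $|\sqrt{Y_j}-\sqrt{\theta_j}|>\sqrt\Lambda/2$ is at most $K(n+1)e^{-\Lambda/4}\le\eps/100$. Keep only the injections for which neither event occurs. They contribute at least $(1-3\eps/100)Q(\theta)$.

We now move $\theta$ to the grid.
\begin{itemize}
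\item If $k\le K$, raise every entry below $\min\Theta$ to $\min\Theta$. No monomial $\prod_j\theta_j^{Y_j}$ decreases, and the sum of the entries grows by at most $2\tau\le\eps/50$.
\item If $k>K$, let $s$ be the sum of the small entries, and replace them by $q=\lceil s/\tau\rceil+n$ entries equal to $\tau$. For a given set of $r\le n$ symbols of count one, the assignments to small entries had total monomial weight at most $s^r$. They now have weight $q(q-1)\cdots(q-r+1)\tau^r\ge s^r$. The sum of the entries grows by at most $(n+1)\tau\le\eps/50$. The new length is at most $n/\tau+n+1\le K<k$.
\end{itemize}
In either case, finish by rounding each entry down to $\Theta$. This multiplies each term by at least $(1+\tau)^{-n}\ge1-\eps/100$, and changes each $\sqrt{\theta_j}$ by at most $\tau\sqrt n\le\sqrt\Lambda/2$.

In every term that we have kept, $|\sqrt{Y_j}-\sqrt{\theta_j}|\le\sqrt\Lambda$ for all $j$. The levels of $Y_j$ and $\theta_j$ then differ by at most one, so the term is counted by $\tilde Q$. The relative losses add up to at most $7\eps/100$.\qed

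\subsection{Proof of Proposition~\ref{prop:moment}}

Fix a column cell at level $\ell$ with left endpoint $\theta_0$, and write its points as $\theta_0e^u$ with $0\le u\le\delta_\ell$. If $y$ is within one level of $\ell$, then $|y-\theta_0|\le6(\ell+1)\Lambda$ and
\[
A(y,\theta_0e^u)=\Poi(y;\theta_0)e^{\psi_y(u)},\qquad\psi_y(u)\equiv(y-\theta_0)u-\theta_0(e^u-1-u).
\]
For complex $u$ with $|u|\le2\delta_\ell$,
\begin{equation}\label{eq:psi}
|\psi_y(u)|\le0.1+4\theta_0\delta_\ell^2\le0.11,\qquad|e^{\psi_y(u)}-1|\le0.12.
\end{equation}
For later use, Cauchy's estimate shows that the Taylor polynomial $p_y$ of $e^{\psi_y}$ of degree $\Lambda$ satisfies
\begin{equation}\label{eq:taylor}
|p_y(u)-e^{\psi_y(u)}|\le2^{1-\Lambda}e^{\psi_y(u)},\qquad0\le u\le\delta_\ell.
\end{equation}

Let $\theta_0e^{u_1},\ldots,\theta_0e^{u_q}$ be the entries of $\theta$ in the cell, and let $S$ be any set of $q$ rows within one level of $\ell$. Consider the entire function
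\[
\Phi(z)\equiv\frac1{q!}\per\big(e^{\psi_{y_i}(zu_j)}\big)_{i\in S,\,j\in[q]}.
\]
By \eqref{eq:psi} and Lemma~\ref{lem:aux}\ref{aux:barvinok}, $\Phi$ has no zero in $|z|\le2$. Also $\Phi(0)=1$, and $|\Phi|\le e^{0.11q}$ on that disk. By Lemma~\ref{lem:aux}\ref{aux:borel},
\[
\log\Phi(z)=\sum_{r\ge1}c_rz^r,\qquad|c_r|\le0.22\,q\,2^{-r}.
\]
The coefficient of $z^r$ in $\Phi$ is a homogeneous symmetric polynomial of degree $r$ in $u_1,\ldots,u_q$, and hence so is $c_r$. Thus $c_1,\ldots,c_\Lambda$ are determined by $q$ and the first $\Lambda$ power sums of the $u_j$. These agree for $\theta$ and $\theta'$, so the two values of $\log\Phi(1)$ differ by at most $q2^{-\Lambda}$.

Finally, expand $Z$ according to the set of rows assigned to each column cell. Each nonzero term is a product over the cells of $q!\,\Phi(1)\prod_{i\in S}\Poi(y_i;\theta_0)$. Passing from $\theta$ to $\theta'$ changes its logarithm by at most $k2^{-\Lambda}\le1/K$.\qed

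\subsection{Proof of Proposition~\ref{prop:factor}}

\textbf{Regularity.}
The matrix in \eqref{eq:Z} is $(480\Lambda,e^6)$-regular. Conditions \ref{R1} and \ref{R2} hold by construction. For \ref{R3}, we may assume $A_{ij'}A_{i'j}>0$. The ordering of the levels then makes all four entries positive, and
\[
\frac{A_{ij}A_{i'j'}}{A_{ij'}A_{i'j}}=\exp\big((y_{i'}-y_i)(\log\theta_{j'}-\log\theta_j)\big).
\]
The exponent is nonnegative unless the two rows or the two columns share a cell. If the columns share a cell at level $\ell$, its absolute value is at most $6(\ell+1)\Lambda\delta_\ell\le1$. If the rows share a cell at level $\ell$, it vanishes for $\ell\le1$. For $\ell\ge2$ its absolute value is at most $(\ell-1)\cdot2\log\frac{\ell+2}{\ell-1}\le6$.

Removing inversions one at a time shows that a square submatrix, with its rows and columns sorted, has a positive permanent if and only if its diagonal is positive. Hence $Z(\theta)>0$ implies that every $Z_{s,t}=Z_{s,t}(\theta)$ is positive.

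\medskip\noindent\textbf{A transfer matrix.}
We have $Z=\prod_{t=0}^{\lev(n)}Z_{0,t}/Z_{0,t-1}$, with $Z_{0,-1}=1$. For $t\le D$ the factor equals the one in \eqref{eq:factor}. Fix $t>D$, put $s=t-D$, and work inside the submatrix that defines $Z_{0,t}$.

Call a column \emph{left}, \emph{middle} or \emph{right} according as its level is below $s$, in $[s,t-1]$, or equal to $t$. Call a row left if its level is at most $s$, right if its level is at least $t-1$, and middle otherwise. In any perfect matching, left columns use left rows and right columns use right rows. The middle columns therefore use all middle rows, a set $S$ of left rows and a set $S'$ of right rows. The sizes of $S$ and $S'$ do not depend on the matching.

Let $X(S,S')$ be the permanent of this middle block. Let $X_{\rm L}(S)$ and $X_{\rm R}(S')$ be the permanents of the remaining left and right blocks. If $(S_0,S_0')$ is the pair given by the diagonal matching, then
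\begin{equation}\label{eq:transfer}
\begin{aligned}
Z_{0,t}&=\sum_{S,S'}X_{\rm L}(S)X(S,S')X_{\rm R}(S'),&\qquad Z_{s,t-1}&=X(S_0,S_0'),\\
Z_{0,t-1}&=\sum_SX_{\rm L}(S)X(S,S_0'),&Z_{s,t}&=\sum_{S'}X(S_0,S')X_{\rm R}(S').
\end{aligned}
\end{equation}

\medskip\noindent\textbf{The transfer matrix is nearly of rank one.}
By the diagonal criterion, $X(S,S')>0$ if and only if $S$ can be matched to the first $|S_0|$ middle columns and $S'$ to the last $|S_0'|$. So the support of $X$ is a product $\mathcal S\times\mathcal S'$. By Lemma~\ref{lem:aux}\ref{aux:matroid}, each $S\in\mathcal S$ is connected to $S_0$ within $\mathcal S$ by at most $K$ exchanges of a single row. The same holds for $\mathcal S'$.

For $(S,S')\in\mathcal S\times\mathcal S'$, the quantity
\begin{equation}\label{eq:cross}
\log\frac{X(S,S')X(S_0,S_0')}{X(S,S_0')X(S_0,S')}
\end{equation}
thus telescopes into at most $K^2$ quantities of the same form, each involving one exchange on the left and one on the right. Theorem~\ref{thm:decay}, in the form \eqref{eq:rho2}, applies to each of them with $d=D-1$, $k=K$ and $\Delta^5\log^4K=O(\Lambda^9)$. For large $C$ the factor in the theorem is at most $K^{-6}$, so each of these quantities has absolute value at most $3K^{-6}$. Hence \eqref{eq:cross} has absolute value at most $3K^{-4}$. Substituting into \eqref{eq:transfer},
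\[
\Big|\log\frac{Z_{0,t}\,Z_{s,t-1}}{Z_{0,t-1}\,Z_{s,t}}\Big|\le3K^{-4}.
\]
Summing over the at most $K$ values of $t$ proves \eqref{eq:factor}.\qed

\subsection{Proof of Theorem~\ref{thm:qptas}}

\textbf{Step 1: One representative for each moment vector.}
Number the grid points consecutively by integers in $[0,K^2)$, so that $\log\theta$ is an affine function of the index. The \emph{signature} of a multiset of grid points is the vector of the power sums of its indices, of orders $0,\ldots,\Lambda$. For multisets of size at most $K$ there are $\exp(O(\Lambda^3))$ signatures.

For each column cell we store one multiset for each attainable signature. These are found by induction on the size: extend every stored multiset by every grid point of the cell, and discard repeated signatures. This is the procedure used for sums of indicators in \cite{DP15}. Choosing one stored multiset per cell gives $\exp(O(\Lambda^4))$ possibilities at each level $\ell\ge1$, and $\exp(O(\Lambda^5))$ at level $0$. Call the grid vectors formed in this way \emph{candidates}. Every grid vector is equivalent to a candidate. By Lemma~\ref{lem:band} and Proposition~\ref{prop:moment}, some candidate has
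\begin{equation}\label{eq:candidate}
\tilde Q(\theta)\ge e^{-1/K}(1-\eps/10)Q^*.
\end{equation}

\medskip\noindent\textbf{Step 2: Evaluating a window.}
Whether $Z_{t-D,t}$ is positive can be read from the diagonal. If it is, replace each entry by its polynomial approximation \eqref{eq:taylor}. The window contains $O(D\Lambda+\Lambda^2)$ column cells, and each contributes $\Lambda+1$ monomials. The new matrix therefore has entries $\langle U_i,V_j\rangle$ with explicit vectors $U_i,V_j\in\R^q$, where $q=O(\Lambda^{12})$.

The Taylor terms decay geometrically, so rounding the coordinates of these vectors to rationals with relative error $K^{-9}$ changes each entry by a relative $O(K^{-9})$. Altogether the permanent changes by a factor between $\exp(-K^{-4})$ and $\exp(K^{-4})$. By Lemma~\ref{lem:aux}\ref{aux:rank}, the new permanent can be computed exactly in time $K^{O(q)}=\exp(O(\Lambda^{13}))$. The same applies to $Z_{t-D,t-1}$.

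\medskip\noindent\textbf{Step 3: Dynamic programming.}
For each $k$ with $m\le k\le\min(k_0,K)$, build a directed graph with layers $t=0,\ldots,\lev(n)$. A node in layer $t$ specifies the stored multisets at levels $t-D,\ldots,t$, negative levels being empty, and the number of entries below level $t-D$. Keep the node if the number of entries up to level $t$ is at most $k$ and $Z_{t-D,t}>0$. In the first layer the number of earlier entries must be zero, and in the last layer the total must be $k$. Join nodes in consecutive layers when their data are consistent. The weight of a node is the value of $\log(Z_{t-D,t}/Z_{t-D,t-1})$ obtained from Step 2, to additive accuracy $3K^{-4}$.

Paths through all layers correspond exactly to the candidates of length $k$ with a positive diagonal, that is, with $Z>0$. By Proposition~\ref{prop:factor}, the weight of such a path is within $2/K$ of $\log Z$. Maximize the path weight minus $\log(k-m)!$ over all paths and all $k$, and let $\hat\theta$ be the resulting candidate. By \eqref{eq:candidate},
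\[
Q(\hat\theta)\ge\tilde Q(\hat\theta)\ge e^{-5/K}(1-\eps/10)Q^*\ge(1-\eps)Q^*.
\]
By \eqref{eq:normalize}, $\hat\theta/\|\hat\theta\|_1$ is a $(1-\eps)$-approximate PML distribution. Each of the at most $K$ graphs has $\exp(O(D\Lambda^4))=\exp(O(\Lambda^{14}))$ nodes. Since $\Lambda=O(\log(n/\eps))$, the running time is as claimed.\qed

\subsection{Proof of Proposition~\ref{prop:sparse}}

Call a column cell \emph{active} if it is within one level of $0$ or of some count $y_i$. If $Z(\theta)>0$, every entry of $\theta$ lies in an active cell. If the counts occupy $\nu$ levels, then $\sum_{\ell<\nu}\ell^2\Lambda\le n$, so $\nu=O(1+(n/\Lambda)^{1/3})$. Hence
\begin{equation}\label{eq:active}
(\Lambda+2)\cdot\#\{\text{active cells}\}=O(n^{1/3}\Lambda^{5/3}+\Lambda^3).
\end{equation}

Start from the vector in Lemma~\ref{lem:band}. We reduce each cell to at most $\Lambda+2$ distinct values, by an extremal argument of the kind used in \cite{DKS16}. Let $u_1,\ldots,u_q$ be the logarithms of the entries in the cell, and let $u_-,u_+$ be their minimum and maximum. Among the points of $[u_-,u_+]^q$ with the same first $\Lambda$ power sums, choose one that maximizes the power sum of order $\Lambda+1$.

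Suppose that $\Lambda+1$ of its coordinates were distinct and in $(u_-,u_+)$. The map from these coordinates to the first $\Lambda+1$ power sums would have a nonsingular Jacobian, by the Vandermonde formula. The last power sum could then be increased with the others fixed, a contradiction. So the chosen point has at most $\Lambda+2$ distinct coordinates.

The new vector is equivalent to the old one. Round its entries down to the grid. They stay in their cells, because $e^{u_-}\in\Theta$, and the number of distinct values does not increase. By Proposition~\ref{prop:moment}, the final value of $\tilde Q$ is at least $(1+\tau)^{-n}e^{-1/K}(1-\eps/10)Q^*\ge(1-\eps)Q^*$.\qed

\subsection{Proof of Theorem~\ref{thm:poly}}

Take $\eps=1/2$, so that $K=400n^2$. Let $r=O(n^{1/3}\log^{5/3}n)$ be an integer that is at least $n^{1/3}$ and at least the left side of \eqref{eq:active}.

For a distribution $G$ on $\Theta$, put $f_G(y)\equiv\sum_{\theta\in\Theta}G(\theta)A(y,\theta)$. For a vector $N$ of nonnegative integers indexed by $\Theta$ and with sum $k$, let $\theta_N$ be the vector containing $N(\theta)$ copies of each $\theta$. Let $\Mult_G(N)$ be the probability that $k$ independent draws from $G$ have histogram $N$. Expanding the product and grouping its terms by histogram gives
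\begin{equation}\label{eq:types}
\frac{k!}{(k-m)!}\prod_{i=1}^kf_G(y_i)=\sum_N\Mult_G(N)\,\tilde Q(\theta_N).
\end{equation}
Denote this quantity by $V_k(G)$. The algorithm has three steps.

\medskip\noindent\textbf{Step 1: Compute the NPMLE.}
For each $k$ with $m\le k\le\min(k_0,K)$, maximize the concave function $\log V_k$ to within additive error one, over the distributions on $\Theta$ whose weights are all at least $1/(2k|\Theta|)$. On this set the partial derivatives are bounded by $2k^2|\Theta|$, so projected gradient ascent takes polynomial time. The restriction costs at most a factor $(1-\frac1{2k})^k\ge\frac12$, as one sees by mixing with the uniform distribution. Keep the best pair $(k,\hat G)$.

Let $\theta^\circ$ be the vector in Proposition~\ref{prop:sparse}, of length $k^\circ$ and with empirical distribution $G^\circ$. It has at most $r$ distinct entries. Keeping its term in \eqref{eq:types} and using Lemma~\ref{lem:aux}\ref{aux:types}, we obtain
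\[
V_k(\hat G)\ge\frac{V_{k^\circ}(G^\circ)}{2e}\ge\frac{(K+1)^{-r}}{4e}\,Q^*.
\]

\medskip\noindent\textbf{Step 2: Match local moments.}
In each active cell, replace $\hat G$ by a nonnegative measure on at most $\Lambda+1$ grid points of that cell, having the same moments of $\log\theta$ of orders $0,\ldots,\Lambda$. In terms of grid indices this is a basic feasible solution of a rational linear program, so it can be found in polynomial time. Discard the inactive cells, which contribute to no $f_{\hat G}(y_i)$, and normalize. The resulting distribution $G$ has at most $r$ atoms. By \eqref{eq:taylor},
\[
V_k(G)\ge\Big(\frac{1-2^{1-\Lambda}}{1+2^{1-\Lambda}}\Big)^kV_k(\hat G)\ge\frac12V_k(\hat G).
\]

\medskip\noindent\textbf{Step 3: Sample from the posterior.}
Independently for $i\in[k]$, draw $\hat\theta_i=\theta$ with probability $G(\theta)A(y_i,\theta)/f_G(y_i)$. By the expansion leading to \eqref{eq:types}, the histogram of $\hat\theta$ equals $N$ with probability
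\[
\pi(N)=\frac{\Mult_G(N)\tilde Q(\theta_N)}{V_k(G)}\le\frac{\tilde Q(\theta_N)}{V_k(G)}.
\]
At most $(K+1)^r$ histograms can occur. With probability at least $1-(K+1)^{-r}$, the one that is drawn therefore has $\pi(N)\ge(K+1)^{-2r}$. In that case
\[
Q(\hat\theta)\ge\tilde Q(\hat\theta)\ge(K+1)^{-2r}V_k(G)\ge\frac{(K+1)^{-3r}}{8e}\,Q^*.
\]
Since $(K+1)^{-r}\le\frac12e^{-n^{1/3}}$, it suffices to carry out the sampling to within total variation distance $\frac12e^{-n^{1/3}}$, which takes polynomial time. Output $\hat\theta/\|\hat\theta\|_1$. The theorem follows from \eqref{eq:normalize} and $r\log(K+1)=O(n^{1/3}\log^{8/3}n)$.\qed

\appendix
\section{Auxiliary results}\label{app:aux}

\begin{lemma}\label{lem:aux}
The following facts are known.
\begin{enumerate}[label=(\alph*)]
\item\label{aux:barvinok} (Zero-free region \cite{Bar16}) A complex square matrix whose entries are all within distance $0.195$ of $1$ has a nonzero permanent.
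\item\label{aux:borel} (Borel--Carath\'eodory inequality) If $\sum_{r\ge1}c_rz^r$ is analytic on $|z|\le2$ and its real part is at most $M$ there, then $|c_r|\le2M\,2^{-r}$.
\item\label{aux:matroid} (Basis exchange in transversal matroids \cite{Oxl11}) In a bipartite graph, consider the sets of rows that can be perfectly matched to a fixed set of $q$ columns. Any two of them are connected within this family by at most $q$ exchanges of a single row.
\item\label{aux:rank} (Permanents of low rank \cite{Bar96}) For $U_1,\ldots,U_k,V_1,\ldots,V_k\in\R^q$,
\[
\per\big(\langle U_i,V_j\rangle\big)=\sum_{N\in\Z_+^q,\ |N|=k}\Big(\prod_{s=1}^qN_s!\Big)\cdot[z^N]\prod_i\langle U_i,z\rangle\cdot[z^N]\prod_j\langle V_j,z\rangle,
\]
where $[z^N]$ extracts a coefficient. The right side can be computed with $(k+1)^{O(q)}$ arithmetic operations.
\item\label{aux:types} (Method of types \cite[Section 11.1]{CT06}) If $N$ has sum $k$ and at most $r$ nonzero coordinates, then $\Mult_{N/k}(N)\ge(k+1)^{-r}$.
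\end{enumerate}
\end{lemma}

\end{document}
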